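\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\bC{{\mathbb C}}
\newcommand\bR{{\mathbb R}}
\newcommand\bH{{\mathbb H}}
\newcommand\bV{{\mathbb V}}
\newcommand\CC{{\mathcal C}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fr{{\mathfrak r}}
\newcommand\wt{\widetilde}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\id{\operatorname{id}}
\newcommand\tr{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
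\numberwithin{equation}{section}

\begin{document}

\title[Irreducibility of parabolic induction]{An irreducibility criterion for parabolic induction in classical $p$-adic groups and graded Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an arbitrary irreducible representation of a classical $p$-adic group, and let $\pi$ be a representation of a general linear group such that $\pi\times\pi$ is irreducible. We prove that $\pi\rtimes\sigma$ is irreducible if and only if the leading term of the standard intertwining operator is bijective on $\pi\rtimes\sigma$ and is a scalar on $\delta\rtimes\sigma$ for every self-dual factor $\delta$ of $\pi$.

We deduce that $\pi_1\times\dots\times\pi_r\rtimes\sigma$ is irreducible exactly when all the corresponding corank one inductions are, provided that $\pi_i\times\pi_i$ is irreducible for all but at most one $i$. We also deduce that the Knapp--Stein irreducibility criterion extends from discrete series to all unitary inducing data. The proofs use graded Hecke algebras and Drinfeld's functor.
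\end{abstract}

\maketitle

\section{Introduction}

Fix a non-Archimedean local field $F$ of characteristic different from $2$. Let $(G_d)_{d\ge0}$ be a Witt tower of symplectic, odd special orthogonal, full even orthogonal or unitary groups over $F$, indexed by the split rank. In the unitary case $E$ is the quadratic extension of $F$ defining the tower, and otherwise $E=F$. All representations are complex, smooth and of finite length. We write $\times$ for normalized parabolic induction in general linear groups over $E$, and $\pi\rtimes\sigma$ for normalized induction from $GL_k(E)\times G_d$ to $G_{k+d}$. Put $\nu=|\det|_E$.

Let $\pi$ be an irreducible representation of $GL_k(E)$, and let $\wt\pi$ be its contragredient, composed with Galois conjugation if $E\ne F$. We call $\pi$ \emph{self-dual} if $\wt\pi\cong\pi$. A \emph{factor} of $\pi$ is a representation $\delta$ such that $\pi\cong\pi'\times\delta$ for some $\pi'$; we allow $\delta=\pi$. Following \cite{LM2}, $\pi$ is \emph{$\square$-irreducible} if $\pi\times\pi$ is irreducible. Irreducible unitary, generic and unramified representations have this property, and so do ladder representations \cite{B,LM1}.

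Let $\sigma$ be an irreducible representation of $G_d$. The standard intertwining operator from $\pi\nu^s\rtimes\sigma$ to $\wt\pi\nu^{-s}\rtimes\sigma$ is meromorphic in $s$. Its first nonzero Laurent coefficient at $s=0$ is a homomorphism
\[
K_{\pi,\sigma}:\pi\rtimes\sigma\longrightarrow\wt\pi\rtimes\sigma .
\]
For self-dual $\pi$ we regard it as an endomorphism, well defined up to a constant.

When $\sigma$ is supercuspidal, the reducibility of $\pi\rtimes\sigma$ was studied by E.~Lapid and M.~Tadi\'c \cite{LT}, who determined it for ladder representations $\pi$. D.~Ciubotaru and V.~Heiermann \cite{CH} then showed that the answer is independent of the supercuspidal $\sigma$, as long as the support of $\pi$ avoids the cuspidal reducibility points. Lapid and Tadi\'c proposed going beyond supercuspidal $\sigma$ as the next step. In this paper $\sigma$ is arbitrary.

Our main result (Theorem \ref{t:main}) says that, for $\square$-irreducible $\pi$, the representation $\pi\rtimes\sigma$ is irreducible if and only if
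\begin{enumerate}
\item[(i)] $K_{\pi,\sigma}$ is bijective, and
\item[(ii)] $K_{\delta,\sigma}$ is a scalar for every self-dual factor $\delta$ of $\pi$.
\end{enumerate}
This is the counterpart for classical groups of the irreducibility criterion of Kang--Kashiwara--Kim--Oh \cite{KKKO}, which Lapid and M\'inguez \cite{LM2} carried over to $GL_n$. In that setting only the analogue of (i) occurs.

The criterion has two consequences. The first is a reduction to corank one (Theorem \ref{t:corank}). If all but at most one of the irreducible representations $\pi_i$ are $\square$-irreducible, then $\pi_1\times\dots\times\pi_r\rtimes\sigma$ is irreducible if and only if
\[
\pi_i\rtimes\sigma,\qquad \pi_i\times\pi_j,\qquad \pi_i\times\wt\pi_j\qquad(i\ne j)
\]
are all irreducible. For symplectic and split odd orthogonal groups, this was proved by C.~Jantzen \cite[Theorem 3.3]{J1} for essentially square integrable data, and by B.~Bo\v snjak and A.~Stadler \cite[Theorem 1.2]{BS} for essentially Speh representations $\pi_i$ and $\sigma$ of Arthur type. C.~Luo \cite[Conjecture 4.4]{Luo} conjectured such a reduction for arbitrary irreducible data, and proved it for supercuspidal data. The analogue for $GL_n$ is due to D.~Hernandez \cite{He}; see also \cite{GM}.

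The second consequence concerns unitary induction (Theorem \ref{t:unitary}). For every irreducible unitary representation of a Levi subgroup, reducibility is detected by the self-intertwining operators of corank one. In particular, $\pi\rtimes\sigma$ is irreducible whenever $\pi$ and $\sigma$ are unitary and $\pi$ has no self-dual factor on a group of positive rank. For discrete series this is part of the theory of the $R$-group \cite{S}. For data of Arthur type, the induced representation can be decomposed by means of Arthur's classification \cite{A}. That classification is not used here.

The criterion is phrased in terms of intertwining operators, and we do not turn it into a combinatorial rule. We also do not settle Luo's conjecture when two or more of the $\pi_i$ fail to be $\square$-irreducible.

In section \ref{s:hecke} we pass to graded Hecke algebras, using the equivalences of \cite{H,CH}. From \cite{KKKO} we take the idea of moving a second copy of $\pi$ through $\pi\rtimes\sigma$, using that the intertwining operator on $\pi\times\pi$ is a scalar. A similar device was used earlier for Yangians and twisted Yangians \cite{NT,Mu}. In a classical group the second copy is reflected and crosses $\pi$ again, so the argument of \cite{KKKO} does not conclude. What it gives, after applying Drinfeld's functor, is an algebra of operators which act on the tensor factor attached to $\pi$ and preserve all subrepresentations. The main point, proved in section \ref{s:drinfeld}, is that this algebra is the full matrix algebra of a factor of $\pi$, and that the complementary factor is self-dual. The self-dual case is then treated by a first order expansion. The criterion is proved for Hecke algebras in section \ref{s:irred}, and for groups in section \ref{s:groups}.

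\section{Bernstein components and graded Hecke algebras}\label{s:hecke}

\subsection{}
Let $W_n$ be the group of signed permutations of $x_1,\dots,x_n$, and let $c\in\bC$. We take the simple roots $\alpha_i=x_i-x_{i+1}$ for $i<n$, with parameter $k_{\alpha_i}=1$, and $\alpha_n=2x_n$, with parameter $k_{\alpha_n}=c$. The graded Hecke algebra $\bH^B_n=\bH^B_n(c)$ is $\bC[W_n]\otimes\bC[x_1,\dots,x_n]$, with the relations
\[
fs_\alpha-s_\alpha\, s_\alpha(f)=k_\alpha\,\frac{f-s_\alpha(f)}{\alpha}
\]
for polynomials $f$ and simple roots $\alpha$. Let $\bH^A_n$ be the subalgebra generated by $S_n$ and the $x_i$. Modules are finite dimensional, and $n$ is called their degree. The letters $A,B$ denote modules of type $A$, and $M$ denotes a module of type $B$. We write $A\times B$ and $A\rtimes M$ for induction from $\bH^A_n\otimes\bH^A_m$ to $\bH^A_{n+m}$ and from $\bH^A_n\otimes\bH^B_m$ to $\bH^B_{n+m}$.

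Let $A^\theta$ be the twist of $A$ by the automorphism $x_i\mapsto-x_{n+1-i}$, $s_{\alpha_i}\mapsto s_{\alpha_{n-i}}$. Then $(A\times B)^\theta\cong B^\theta\times A^\theta$. A simple module $A$ is \emph{self-dual} if $A^\theta\cong A$, and \emph{real} if $A\times A$ is simple. Factors are defined as in the introduction. For an indeterminate $u$, let $A(u)$ be the space $A[[u]]$ with $x_i$ acting by $x_i+u$.

A simple $\bH^A_n$-module is determined by its weights, counted with multiplicity \cite[Theorem 5.3.1]{Kl}. In particular, it is isomorphic to its dual with respect to the anti-automorphism fixing the $x_i$ and the simple reflections.

\subsection{}\label{ss:intertwiners}
The elements $\varphi_\alpha=s_\alpha\alpha-k_\alpha$ satisfy the braid relations, and so define elements $\varphi_w$ for $w\in W_n$ (cf.\ \cite[\S5]{Lu}). One has $\varphi_\alpha^2=k_\alpha^2-\alpha^2$ and $f\varphi_w=\varphi_w\,w^{-1}(f)$. Moreover $\varphi_ws_\alpha=s_{w\alpha}\varphi_w$ when $\alpha$ and $w\alpha$ are simple. Take for $w$ the element which exchanges the two blocks of coordinates, or the one which reverses and negates the first block. Right multiplication by $\varphi_w$ defines the \emph{standard operators}
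\begin{equation}\label{e:standard}
A(u)\times B\to B\times A(u),\qquad A(u)\rtimes M\to A^\theta(-u)\rtimes M .
\end{equation}
They are functorial in $A$, $B$ and $M$. By the formula for $\varphi_\alpha^2$, they become bijective when $u$ is inverted. Reducing modulo $u$, we see that $A\times B$ and $B\times A$ have the same composition factors, and so do $A\rtimes M$ and $A^\theta\rtimes M$. In particular, every factor of a real module is real.

\begin{lemma}\label{l:rankone}
Let $A,B,M$ be simple. In each of the two cases of \eqref{e:standard}, the $\bC[[u]]$-linear homomorphisms from the source to the target form a free $\bC[[u]]$-module of rank one.
\end{lemma}

\begin{proof}
This module is finitely generated and torsion free. It therefore suffices to show that the source has only scalar endomorphisms over $\bC((u))$. The inducing subspace is the sum of the generalized weight spaces with weights in $(u,\dots,u,0,\dots,0)+\bC^{n+m}$, because the stabilizer of $(u,\dots,u,0,\dots,0)$ is the Weyl group of the inducing subalgebra. Any endomorphism preserves this subspace, and Schur's lemma applies.
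\end{proof}

We denote generators of these two modules by $R_{A,B}(u)$ and $K_{A,M}(u)$. Their values $R_{A,B}$ and $K_{A,M}$ at $u=0$ are nonzero. Translating all the $x_i$ by $-u$, we may also view $R_{A,B}(u)$ as a homomorphism $A\times B(-u)\to B(-u)\times A$.

\begin{lemma}\label{l:RKR}
Let $A,B,M$ be simple. The homomorphism
\begin{equation}\label{e:RKR}
\bigl(R_{B,A^\theta}(u)\rtimes1\bigr)\circ\bigl(1\rtimes K_{A,M}(u)\bigr)\circ\bigl(R_{A,B}(u)\rtimes1\bigr)
\end{equation}
from $A(u)\rtimes(B\rtimes M)$ to $A^\theta(-u)\rtimes(B\rtimes M)$ maps $A(u)\rtimes L$ into $A^\theta(-u)\rtimes L$, for every submodule $L$ of $B\rtimes M$.
\end{lemma}

\begin{proof}
The Weyl group element attached to the pair $(A,B\rtimes M)$ is the product of those attached to the three steps in \eqref{e:RKR}, and the lengths add. So the standard operator for $(A,B\rtimes M)$ is \eqref{e:RKR} multiplied by a nonzero element of $\bC[[u]]$. The standard operator has the required property by functoriality. The scalar can be removed, since $A^\theta(-u)\rtimes\bigl((B\rtimes M)/L\bigr)$ has no $u$-torsion.
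\end{proof}

\subsection{}
By a \emph{line} we mean a set $\ell=\{\rho\nu^t,\ \wt\rho\nu^t: t\in\bR\}$, where $\rho$ is an irreducible unitary supercuspidal representation of a general linear group. Put $\Xi_\ell=\bR$ if $\wt\rho\cong\rho$, and $\Xi_\ell=\bR\pm\sqrt{-1}$ otherwise. Let $I$ be a finite set of lines, and let $\sigma_0$ be an irreducible supercuspidal representation of some $G_{d_0}$. Denote by $\CC^{GL}_I$ the category of representations of general linear groups with supercuspidal support in $I$. Denote by $\CC_{I,\sigma_0}$ the category of representations of the groups $G_d$ whose supercuspidal support is formed from $I$ and $\sigma_0$. The following proposition collects known results in the form that we need.

\begin{proposition}\label{p:dictionary}
There are real numbers $c_\ell$ such that $\CC^{GL}_I$ and $\CC_{I,\sigma_0}$ are equivalent to the direct sums, over all $(n_\ell)_{\ell\in I}$, of the categories of those modules over
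\[
\bigotimes_{\ell\in I}\bH^A_{n_\ell},\qquad\text{respectively}\qquad\bigotimes_{\ell\in I}\bH^B_{n_\ell}(c_\ell),
\]
on which the $x_i$ of the $\ell$-th factor have their eigenvalues in $\Xi_\ell$. The equivalences commute with the functors $\times$ and $\rtimes$.

If an irreducible $\pi$ corresponds to $\bigotimes A_\ell$, then $\wt\pi$ corresponds to $\bigotimes A_\ell^\theta$. The truncations modulo $s^j$ of the family $\pi\nu^s$ correspond, compatibly in $j$ and with $u=s$, to those of the tensor product of the $A_\ell(u)$ over $\bC[[u]]$.
\end{proposition}

\begin{proof}
By \cite[\S\S2.5--2.6]{CH}, which refines \cite{J2}, both categories are tensor products over $\ell\in I$, compatibly with induction. We may thus assume that $I=\{\ell\}$.

Suppose that $\wt\rho\cong\rho$. By \cite{H} and \cite[Theorem 2.5 and \S4.2]{CH}, the Bernstein components in question are the module categories of affine Hecke algebras for the root data of $GL(n)$ and $SO(2n+1)$, compatibly with induction. The extended algebra of type $D$ is a specialization of the second one. Lusztig's reduction \cite[Theorem 9.3]{Lu}, which commutes with induction by \cite[Theorem 6.2]{BM}, leads to graded algebras and real weights. In this construction the $x_i$ are the coordinates $t_i$ on the family $\rho\nu^{t_1}\otimes\dots\otimes\rho\nu^{t_n}$. Twisting by $\nu^s$ translates them by $s$, and the weights of a module are the exponents of the Jacquet module. The exponents of $\wt\pi$ are those of $\pi$, reversed and negated. This gives the assertion on $\wt\pi$.

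Suppose that $\wt\rho\not\cong\rho$. Let $\CC_\rho$ be the category of representations of general linear groups supported in $\{\rho\nu^t\}$. As above, and after a translation, it is equivalent to the category of type $A$ modules with eigenvalues in $\bR+\sqrt{-1}$. Extend $\pi\mapsto\wt\pi$ to a covariant functor by using the automorphism $g\mapsto{}^t\bar g^{-1}$. Through this functor and $\theta$, the category $\CC_{\wt\rho}$ corresponds to eigenvalues in $\bR-\sqrt{-1}$. By the geometric lemma, induction gives equivalences $\CC_\rho\otimes\CC_{\wt\rho}\to\CC^{GL}_I$ and $\CC_\rho\to\CC_{I,\sigma_0}$. For $\pi',\tau$ in $\CC_\rho$ and $\pi''$ in $\CC_{\wt\rho}$ there is a functorial isomorphism
\[
(\pi'\times\pi'')\rtimes(\tau\rtimes\sigma_0)\cong(\pi'\times\tau\times\wt{\pi''})\rtimes\sigma_0,
\]
because the intertwining operators involved are regular and invertible. The same statements hold for the graded algebras with $c_\ell=0$, since the roots involved take non-real values. Matching the two descriptions proves the proposition.
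\end{proof}

\begin{corollary}\label{c:K}
If the irreducible representations $\pi$ and $\sigma$ correspond to $\bigotimes A_\ell$ and $\bigotimes M_\ell$, then $K_{\pi,\sigma}$ corresponds to a nonzero multiple of $\bigotimes K_{A_\ell,M_\ell}$.
\end{corollary}

\begin{proof}
Multiply the standard intertwining operator by the power of $s$ which makes it regular and nonzero at $0$. Its truncations define a $\bC[[u]]$-linear homomorphism
\[
\bigotimes\bigl(A_\ell(u)\rtimes M_\ell\bigr)\longrightarrow\bigotimes\bigl(A^\theta_\ell(-u)\rtimes M_\ell\bigr)
\]
which is nonzero modulo $u$. By Lemma \ref{l:rankone}, it is a unit times $\bigotimes K_{A_\ell,M_\ell}(u)$.
\end{proof}

\section{Drinfeld's functor}\label{s:drinfeld}

This section involves only type $A$. Drinfeld's functor \cite{D} turns $\times$ into the tensor product of modules over a Yangian. We need the coproduct of the Yangian but not its defining relations, so we recall the construction without them.

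\subsection{$J$-modules}
Let $\bV=\bC^N$ and $\fg=\mathfrak{sl}_N$. Let $(\xi_a)$ and $(\xi^a)$ be dual bases of $\fg$ for the trace form.

\begin{definition}
A \emph{$J$-module} is a finite dimensional $\fg$-module $V$ with a $\fg$-equivariant linear map $J:\fg\to\End V$. Morphisms and submodules are taken with respect to both $\fg$ and $J$. On a tensor product of $J$-modules, $J(\xi)$ is defined as
\[
J(\xi)\otimes1+1\otimes J(\xi)+\omega(\xi),\qquad\text{where }\ \omega(\xi)=\tfrac12\sum_a[\xi,\xi_a]\otimes\xi^a .
\]
\end{definition}

Let $V(u)$ be $V[[u]]$ with $J(\xi)$ replaced by $J(\xi)+u\xi$. Write $\xi^T$ for the transpose of a matrix and $e^*$ for the dual of a linear map. Let $V^\vee$ be the dual space of $V$, on which $\xi$ acts by $(\xi^T)^*$ and $J(\xi)$ acts by $-J(\xi^T)^*$. The definitions give
\[
(U\otimes V)^\vee=U^\vee\otimes V^\vee,\qquad V(u)^\vee=V^\vee(-u).
\]

The elements $y_i=x_i-\frac12\sum_{j>i}s_{ij}+\frac12\sum_{j<i}s_{ij}$ of $\bH_n^A$ satisfy $wy_iw^{-1}=y_{w(i)}$ for $w\in S_n$. For an $\bH^A_n$-module $A$, the space of coinvariants $\Phi(A)=(A\otimes\bV^{\otimes n})_{S_n}$ is therefore a $J$-module, with
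\begin{equation}\label{e:J}
J(\xi)=\sum_iy_i\otimes\xi^{(i)} .
\end{equation}
Here $\xi^{(i)}$ is the action of $\xi$ on the $i$-th copy of $\bV$.

\begin{lemma}\label{l:drinfeld}
Assume that all degrees are smaller than $N$.
\begin{enumerate}
\item[(a)] The functor $\Phi$ is fully faithful, also for families over $\bC[[u]]$, and it preserves simplicity.
\item[(b)] One has $\Phi(A\times B)=\Phi(A)\otimes\Phi(B)$ and $\Phi(A(u))=\Phi(A)(u)$. If $A$ is simple, then $\Phi(A^\theta)\cong\Phi(A)^\vee$.
\item[(c)] If $A$ is simple, every decomposition $\Phi(A)\cong V_0\otimes V_1$ into $J$-modules comes from a decomposition $A\cong A_0\times A_1$ with $\Phi(A_i)=V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $v\mapsto v\otimes e_1\otimes\dots\otimes e_n$ identifies $A$ with a weight space of $\Phi(A)$. On it, $y_i$ acts as $E_{iN}J(E_{Ni})$. Together with Schur--Weyl duality, this proves (a).

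Let $n=\deg A$. On the subspace $A\otimes B$ of $A\times B$ we have
\begin{equation}\label{e:yind}
y_i=y_i^A-\tfrac12\sum_{j>n}s_{ij}\quad(i\le n),\qquad y_j=y_{j-n}^B+\tfrac12\sum_{i\le n}s_{ij}\quad(j>n).
\end{equation}
In the coinvariants, $s_{ij}$ may be replaced by the flip $P_{ij}$ of two copies of $\bV$. So the two sums contribute $\frac12\sum_{i\le n<j}[\xi^{(i)},P_{ij}]=\omega(\xi)$ to \eqref{e:J}. This proves the first formula in (b), and the second is clear. Conjugation by the longest element of $S_n$ identifies $A^\theta$ with the module obtained from $A$ by changing the sign of every $y_i$. Since a simple module is isomorphic to its dual, the third formula follows.

For (c), consider first an $S_n$-module $A$ with $0<n<N$. Formula \eqref{e:J} attaches a map $J$ to any equivariant family $(y_i)$ of endomorphisms of $A$, whether or not the relations of $\bH_n^A$ hold. We saw that this assignment is injective, and its source has dimension $\dim\End_{S_{n-1}}A$. On the other hand, Mackey's formula gives
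\[
\Hom_\fg(\mathfrak{gl}_N,\End\Phi(A))\cong\End_{S_{n+1}}(\Ind_{S_n}^{S_{n+1}}A)\cong\End_{S_n}A\oplus\End_{S_{n-1}}A,
\]
and the center of $\mathfrak{gl}_N$ accounts for $\dim\End_{S_n}A$. So the assignment is bijective.

Now let $\Phi(A)\cong V_0\otimes V_1$. Let $\lambda$ and $\mu$ be highest weights of constituents of $V_0$ and $V_1$, written as partitions with fewer than $N$ parts. Then $\lambda+\mu$ is a highest weight of $\Phi(A)$, so $|\lambda|+|\mu|=n$. Hence $V_i=\Phi(A_i)$ for $S_{n_i}$-modules $A_i$ carrying equivariant families, where $n_0+n_1=n$. By the bijectivity just proved and the computation in (b), $A$ is induced from $A_0\otimes A_1$ as an $S_n$-module, and the $y_i$ act by \eqref{e:yind}. Thus each $x_i$ preserves $A_0\otimes A_1$ and acts on the appropriate tensor factor only. The relations on $A_0$ and $A_1$ now follow from those on $A$, and $A\cong A_0\times A_1$.
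\end{proof}

\subsection{Stable subalgebras}
For $J$-modules $V,V'$ and a linear map $e:V\to V'$, put
\[
\nabla_\xi(e)=[J(\xi),e]-\tfrac12\sum_a\bigl[[\xi,\xi_a],e\bigr]\,\xi^a .
\]
We call a subspace of $\Hom_\bC(V,V')$ \emph{stable} if it is preserved by $e\mapsto[\xi,e]$ and by $\nabla_\xi$, for all $\xi\in\fg$. For Yangian modules this is stability under the adjoint action. If $S$ is stable, the definition shows that $SV$ is a $J$-submodule of $V'$. Expanding the commutators gives
\begin{equation}\label{e:leibniz}
\nabla_\xi(ef)=\nabla_\xi(e)f+e\nabla_\xi(f)+\tfrac12\sum_a\bigl[[\xi,\xi_a],e\bigr]\,[\xi^a,f].
\end{equation}
So products of stable subspaces are stable. All subalgebras below contain $1$.

\begin{proposition}\label{p:factor}
Let $V$ be a simple $J$-module and $D\subset\End V$ a stable subalgebra. Then there is a decomposition $V=V_0\otimes V_1$ into $J$-modules such that $D=\End(V_0)\otimes1$. The isomorphism classes of $V_0$ and $V_1$ are determined by $D$.
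\end{proposition}

\begin{proof}
We use twice the classical fact that a derivation of a finite dimensional complex algebra preserves its radical. Let $\fn$ be the radical of $D$. It is preserved by $\fg$. By \eqref{e:leibniz} we get $\nabla_\xi(\fn^k)\subset\fn^{k-1}$. For $e\in\fn^i$ and $f\in\fn^j$, the last term of \eqref{e:leibniz} lies in $\fn^{i+j}$. Hence $\nabla_\xi$ induces a derivation of degree $-1$ of the graded algebra $\bigoplus_k\fn^k/\fn^{k+1}$. This derivation preserves the radical, which is the part of positive degree. So $\nabla_\xi(\fn)\subset\fn$. It follows that $\fn V$ is a proper submodule of $V$, and thus $\fn=0$.

Let $p$ be a central idempotent of $D$. It commutes with $\fg$, because the derivations of $D$ are inner. Then \eqref{e:leibniz} gives $\nabla_\xi(p)=2p\nabla_\xi(p)$, whence $\nabla_\xi(p)=0$. So $p$ is an endomorphism of the $J$-module $V$, and it equals $0$ or $1$. Therefore $D$ is a matrix algebra, and $V=V_0\otimes V_1$ as a vector space, with $D=\End(V_0)\otimes1$.

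A traceless operator $T$ with $[T,D]\subset D$ is uniquely of the form $T_0\otimes1+1\otimes T_1$, with $T_0$ and $T_1$ traceless. Applied to the elements of $\fg$, this makes $V_0$ and $V_1$ into $\fg$-modules, so that $\omega(\xi)$ is defined. The operator $J(\xi)-\omega(\xi)$ is traceless, since $\fg$ has no nonzero invariant linear form. Moreover
\[
[J(\xi)-\omega(\xi),\,e\otimes1]=\nabla_\xi(e\otimes1)+\tfrac12\sum_a\bigl[[\xi,\xi_a],e\bigr]\xi^a\otimes1\ \in D .
\]
Hence $J(\xi)-\omega(\xi)=J_0(\xi)\otimes1+1\otimes J_1(\xi)$. The uniqueness of such expressions shows that $J_0$ and $J_1$ are equivariant, and it also gives the last assertion.
\end{proof}

If $V=\Phi(A)$ with $A$ simple, Lemma \ref{l:drinfeld}(c) turns this into a decomposition $A\cong A_0\times A_1$. We call it the \emph{factorization defined by $D$}.

Stable subspaces arise as follows. For a linear map $T:U\otimes V\to U'\otimes V'$, let
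\[
\fr(T)=\{(\lambda\otimes\id)(T):\lambda\in\Hom_\bC(U,U')^*\}\subset\Hom_\bC(V,V')
\]
be the span of its right tensor factors. Suppose that $T$ commutes with $\fg$. Then $[\eta\otimes1,T]=-[1\otimes\eta,T]$ for $\eta\in\fg$. It follows that $\fg$ preserves $\fr(T)$, and that
\begin{equation}\label{e:rightfactors}
[J(\xi),T]=(\id\otimes\nabla_\xi)(T)+[J(\xi)\otimes1,T]+\tfrac12\sum_a\bigl([\xi,\xi_a]\otimes1\bigr)[1\otimes\xi^a,T].
\end{equation}
The last two terms lie in $\Hom_\bC(U,U')\otimes\fr(T)$. In particular, \emph{$\fr(T)$ is stable whenever $T$ is a morphism of $J$-modules}.

\subsection{Two algebras attached to a simple module}\label{ss:two}
Let $A$ be a simple module of degree $n>0$, and take $N>2n$. Put $V=\Phi(A)$ and identify $\Phi(A^\theta)$ with $V^\vee$. Consider the morphisms
\[
R=\Phi(R_{A,A^\theta}):V\otimes V^\vee\to V^\vee\otimes V,\qquad R'=\Phi(R_{A^\theta,A}):V^\vee\otimes V\to V\otimes V^\vee .
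\]
They give nonzero stable subspaces $\fr=\fr(R)\subset\Hom_\bC(V^\vee,V)$ and $\fr'=\fr(R')\subset\Hom_\bC(V,V^\vee)$.

\begin{proposition}\label{p:first}
The subalgebra $D\subset\End V$ generated by $\fr\fr'$ is stable. In the factorization $A\cong A_0\times A_1$ defined by $D$, the module $A_1$ is self-dual.
\end{proposition}

\begin{proof}
Stability follows from \eqref{e:leibniz}. The dual of $\Phi(R_{A,A^\theta}(u))$ is a morphism $V\otimes V^\vee(-u)\to V^\vee(-u)\otimes V$. After a translation by $u$, it is a morphism $V(u)\otimes V^\vee\to V^\vee\otimes V(u)$. By Lemmas \ref{l:rankone} and \ref{l:drinfeld}(a), $R^*$ is therefore proportional to $R$. So $\fr^*=\fr$, where $\fr^*=\{e^*:e\in\fr\}$, and likewise $\fr'^*=\fr'$. Hence the algebra $D'\subset\End V^\vee$ generated by $\fr'\fr$ is $\{e^*:e\in D\}$. In the decomposition $V^\vee=V_0^\vee\otimes V_1^\vee$, it is $\End(V_0^\vee)\otimes1$.

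The stable subspaces $S=D\fr=\fr D'$ and $S'=D'\fr'=\fr'D$ are bimodules over these two matrix algebras. Thus
\[
S=\Hom_\bC(V_0^\vee,V_0)\otimes\fm,\qquad S'=\Hom_\bC(V_0,V_0^\vee)\otimes\fm'
\]
for subspaces $\fm\subset\Hom_\bC(V_1^\vee,V_1)$ and $\fm'\subset\Hom_\bC(V_1,V_1^\vee)$. From $SS'\subset D$ we get $\fm\fm'\subset\bC$. Since $V^\vee$ is simple, $S'V=V^\vee$, and so $SS'\ne0$. Hence $\gamma\gamma'=1$ for some $\gamma\in\fm$ and $\gamma'\in\fm'$. These maps are invertible, as $\dim V_1=\dim V_1^\vee$. The inclusion $\fm\gamma'\subset\bC$ now gives $\fm=\bC\gamma$.

As $\fg$ preserves $S$, it preserves the line $\bC\gamma$, so $\gamma$ commutes with $\fg$. For such a $\gamma$, the definitions give
\[
\nabla_\xi(e\otimes\gamma)=\nabla_\xi(e)\otimes\gamma+e\otimes[J(\xi),\gamma].
\]
Therefore $[J(\xi),\gamma]\in\bC\gamma$. The coefficient is an invariant linear form on $\fg$, hence zero. So $\gamma$ is an isomorphism of $J$-modules $V_1^\vee\to V_1$, and $A_1^\theta\cong A_1$ by Lemma \ref{l:drinfeld}.
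\end{proof}

Suppose now that $A$ is real. Then $R_{A,A}$ is a nonzero scalar, and we normalize the generator so that
\[
\Phi(R_{A,A}(u))=1+uh+O(u^2),\qquad h\in\End(V\otimes V).
\]
This is a morphism $V(u)\otimes V\to V\otimes V(u)$. Its first order term shows that $h$ commutes with $\fg$ and that
\begin{equation}\label{e:h}
[J(\xi),h]=\xi\otimes1-1\otimes\xi .
\end{equation}
Put
\[
\fh=\{(\lambda\otimes\id)(h):\lambda\in(\End V)^*,\ \lambda(1)=0\}.
\]

\begin{proposition}\label{p:second}
Let $A$ be real and self-dual. The subalgebra $D\subset\End V$ generated by $\fh$ is stable. In the factorization $A\cong A_0\times A_1$ defined by $D$, the module $A_1$ is self-dual and $\deg A_1<\deg A$.
\end{proposition}

\begin{proof}
Write $h=h_0+1\otimes h_1$, where the partial trace of $h_0$ over the first factor is zero. Both $h_0$ and $h_1$ commute with $\fg$, and $\fh=\fr(h_0)$. By \eqref{e:h},
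\begin{equation}\label{e:h0}
[J(\xi),h_0]=\xi\otimes1-1\otimes\bigl(\xi+[J(\xi),h_1]\bigr).
\end{equation}
Insert this in \eqref{e:rightfactors} with $T=h_0$, and apply $\lambda\otimes\id$ with $\lambda(1)=0$. We obtain $\nabla_\xi(\fh)\subset\fh+\bC$. So $D$ is stable.

Suppose that $\deg A_1=\deg A$. Then $D=\bC$, so $h_0=e\otimes1$ for some $e$ commuting with $\fg$. By \eqref{e:h0}, the operator $\xi-[J(\xi),e]$ on $V$ is a scalar. Being traceless, it is zero. For $\xi,\eta\in\fg$ we then have
\[
\tr_V(\xi\eta)=\tr_V\bigl([J(\xi),e]\eta\bigr)=\tr_V\bigl(J(\xi)[e,\eta]\bigr)=0 .
\]
This is impossible, because $\fg$ acts nontrivially on $V$.

Finally, dualizing \eqref{e:h} shows that $h^*$ satisfies the same equation on $V^\vee\otimes V^\vee$. Since $V\otimes V$ is simple, a solution of \eqref{e:h} commuting with $\fg$ is unique up to adding a scalar. Hence an isomorphism $V\cong V^\vee$ carries $h$ to $h^*$ plus a scalar. It therefore carries $D$ to $\{e^*:e\in D\}=\End(V_0^\vee)\otimes1$. The uniqueness in Proposition \ref{p:factor} gives $V_1\cong V_1^\vee$, so $A_1$ is self-dual.
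\end{proof}

\section{Irreducibility of induced modules for graded Hecke algebras of type $B$}\label{s:irred}

\subsection{The functor in type $B$}
Write $\bV=\bV_+\oplus\bV_-$, where both summands have dimension at least the degree of every module considered. Let $W_n$ act on $\bV^{\otimes n}$, each sign change acting on its copy of $\bV$ by $\pm1$ on $\bV_\pm$. For a $W_n$-module $M$, put $\Phi(M)=(M\otimes\bV^{\otimes n})_{W_n}$. By Schur--Weyl duality for $W_n$, the $W_n$-submodules of $M$ correspond bijectively to the subspaces of $\Phi(M)$ preserved by $GL(\bV_+)\times GL(\bV_-)$.

As a module over the Weyl group, $A\rtimes M$ is induced from $A\otimes M$. Hence
\[
\Phi(A\rtimes M)=\Phi(A)\otimes\Phi(M),
\]
functorially in $A$ and $M$, and compatibly with induction in stages. The space $\Phi(M)$ is known to carry an action of a twisted Yangian \cite{CGM}, but we do not need it.

\begin{lemma}\label{l:sub}
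Let $A\neq0$, let $M$ be any module, and let $L$ be a submodule of $A\rtimes M$. If $\Phi(L)$ is preserved by $\End(\Phi(A))\otimes1$, then $L=A\rtimes L_1$ for a submodule $L_1$ of $M$.
\end{lemma}

\begin{proof}
We have $\Phi(L)=\Phi(A)\otimes X$ for a subspace $X$ of $\Phi(M)$. This subspace is preserved by $GL(\bV_+)\times GL(\bV_-)$. So $X=\Phi(L_1)$, where $L_1\subset M$ is preserved by the Weyl group, and $L$ is induced from $A\otimes L_1$ as a module over the Weyl group. Thus $A\otimes L_1=L\cap(A\otimes M)$. This intersection is preserved by the inducing subalgebra, so $L_1$ is a submodule of $M$.
\end{proof}

\subsection{Induced modules: corank one}

\begin{proposition}\label{p:lattice}
Let $A$ be a real module of positive degree, let $M$ be simple, and assume that $K_{A,M}$ is bijective.
\begin{enumerate}
\item[(a)] Let $A\cong A_0\times A_1$ be the factorization of Proposition \ref{p:first}. Then $L_1\mapsto A_0\rtimes L_1$ is an isomorphism from the lattice of submodules of $A_1\rtimes M$ onto that of $A\rtimes M$.
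\item[(b)] If $A$ is self-dual and $K_{A,M}$ is a scalar, the same holds for the factorization of Proposition \ref{p:second}.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:two}. Let $L$ be a submodule of $A\rtimes M$, so that $\Phi(L)\subset V\otimes\Phi(M)$. By Lemma \ref{l:sub}, applied to $A_0\rtimes(A_1\rtimes M)$, it suffices to show that $D\otimes1$ preserves $\Phi(L)$. Here $D$ is the algebra defining the factorization.

(a) Let $L'=K_{A,M}(L)\subset A^\theta\rtimes M$. Apply Lemma \ref{l:RKR} with $B=A$, and put $u=0$. Since $R_{A,A}=1$, we get
\[
(R\otimes1)\bigl(V\otimes\Phi(L')\bigr)\subset V^\vee\otimes\Phi(L).
\]
Taking matrix coefficients in the first tensor factor gives $(\fr\otimes1)\Phi(L')\subset\Phi(L)$.

By assumption $K_{A,M}(u)$ is invertible, so we may take $K_{A^\theta,M}(u)=K_{A,M}(-u)^{-1}$. Then $K_{A^\theta,M}(L')=L$. The same argument, applied to the real module $A^\theta$ and to $L'$, gives $(\fr'\otimes1)\Phi(L)\subset\Phi(L')$. So $\fr\fr'\otimes1$ preserves $\Phi(L)$.

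(b) Identify $A^\theta$ with $A$, and normalize the generator so that $\Phi(K_{A,M}(u))=1+u\kappa+O(u^2)$, with $\kappa\in\End(V\otimes\Phi(M))$. For $B=A$, both outer operators in \eqref{e:RKR} are $R_{A,A}(u)\rtimes1$. So \eqref{e:RKR} acts on $(V\otimes V\otimes\Phi(M))[[u]]$ by
\[
1+u\,(2h\otimes1+1\otimes\kappa)+O(u^2).
\]
By Lemma \ref{l:RKR}, the operator $2h\otimes1+1\otimes\kappa$ preserves $V\otimes\Phi(L)$. Apply to its first tensor factor a linear form $\lambda$ with $\lambda(1)=0$. The term containing $\kappa$ disappears, and we find that $\fh\otimes1$ preserves $\Phi(L)$.
\end{proof}

\begin{theorem}\label{t:hecke}
Let $A$ be real and $M$ simple. Then $A\rtimes M$ is simple if and only if $K_{A,M}$ is bijective and $K_{B,M}$ is a scalar for every self-dual factor $B$ of $A$.
\end{theorem}

\begin{proof}
Suppose that $A\rtimes M$ is simple. Then $K_{A,M}$ is injective, hence bijective by dimension. For every factor $B$ of $A$, the module $B\rtimes M$ is simple by exactness of induction. So the second condition follows from Schur's lemma.

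Conversely, assume the two conditions. We show by induction on the degree that $B\rtimes M$ is simple for every self-dual factor $B$ of $A$. This is clear in degree $0$. In positive degree, $B$ is real and $K_{B,M}$ is a nonzero scalar. Proposition \ref{p:lattice}(b) provides a self-dual factor $B_1$ of $B$, of smaller degree, such that $B\rtimes M$ and $B_1\rtimes M$ have isomorphic lattices of submodules. As $B_1$ is again a factor of $A$, the induction hypothesis applies.

Now Proposition \ref{p:lattice}(a) identifies the lattice of submodules of $A\rtimes M$ with that of $A_1\rtimes M$, for a self-dual factor $A_1$ of $A$. Hence $A\rtimes M$ is simple.
\end{proof}

\subsection{Induced modules: arbitrary corank}

\begin{corollary}\label{c:hecke}
Let $B_1,\dots,B_r$ and $M$ be simple, and assume that all but at most one of the $B_i$ are real. Then $B_1\times\dots\times B_r\rtimes M$ is simple if and only if all the modules $B_i\rtimes M$, $B_i\times B_j$ and $B_i\times B_j^\theta$ $(i\ne j)$ are simple.
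\end{corollary}

\begin{proof}
By \S\ref{ss:intertwiners}, the length of the induced module does not change if we permute the $B_i$ or replace some of them by $B_i^\theta$. The conditions are therefore necessary.

Assume that they hold. Suppose that a real $B_i$ is a product $B'\times B''$ of modules of positive degree. Then $B'$ and $B''$ are real, and the conditions still hold after replacing $B_i$ by the two modules $B'$ and $B''$. Indeed, $B'\times B''^\theta$ is simple because $B_i\rtimes M$ is, and the other conditions follow from the same invariance of length. So we may assume that $B_1,\dots,B_{r-1}$ are real and admit no such decomposition.

We argue by induction on the length $r$ of such a list, the case $r=1$ being trivial. Put $A=B_1$, $M_{r+1}=M$ and $M_j=B_j\rtimes M_{j+1}$. By induction, $M_2,\dots,M_{r+1}$ are simple. We claim that, for $2\le j\le r+1$, the operator $K_{A,M_j}$ is bijective, and is a scalar if $A$ is self-dual.

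This holds for $j=r+1$, since $A\rtimes M$ is simple. Assume it for $j+1$, and consider the value at $u=0$ of \eqref{e:RKR} for the triple $(A,B_j,M_{j+1})$:
\[
(R_{B_j,A^\theta}\rtimes1)\circ(1\rtimes K_{A,M_{j+1}})\circ(R_{A,B_j}\rtimes1).
\]
The maps $R_{A,B_j}$ and $R_{B_j,A^\theta}$ are nonzero homomorphisms between simple modules. So the composite is bijective, and by Lemma \ref{l:rankone} it is a multiple of $K_{A,M_j}$. If $A$ is self-dual, the middle operator is a scalar, and so is the endomorphism $R_{B_j,A}R_{A,B_j}$ of the simple module $A\times B_j$. This proves the claim.

Since $A$ has no factor of positive degree other than itself, Theorem \ref{t:hecke} shows that $A\rtimes M_2$ is simple.
\end{proof}

\section{Consequences for classical $p$-adic groups}\label{s:groups}

We return to the notation of the introduction. Any finite collection of irreducible representations of general linear groups, together with one irreducible representation $\sigma$ of $G_d$, lies in the categories of Proposition \ref{p:dictionary} for suitable $I$ and $\sigma_0$.

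\begin{theorem}\label{t:main}
Let $\pi$ be a $\square$-irreducible representation of $GL_k(E)$, and let $\sigma$ be an irreducible representation of $G_d$. Then $\pi\rtimes\sigma$ is irreducible if and only if
\begin{enumerate}
\item[(i)] $K_{\pi,\sigma}$ is bijective, and
\item[(ii)] $K_{\delta,\sigma}$ is a scalar for every self-dual factor $\delta$ of $\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\pi\rtimes\sigma$ and $\wt\pi\rtimes\sigma$ have the same length, necessity follows as in Theorem \ref{t:hecke}.

Assume (i) and (ii), and let $\pi$ and $\sigma$ correspond to $\bigotimes A_\ell$ and $\bigotimes M_\ell$. By Proposition \ref{p:dictionary}, each $A_\ell$ is real, and $\pi\rtimes\sigma$ corresponds to $\bigotimes(A_\ell\rtimes M_\ell)$. By (i) and Corollary \ref{c:K}, each $K_{A_\ell,M_\ell}$ is bijective. A self-dual factor $B$ of $A_\ell$ corresponds to a self-dual factor $\delta$ of $\pi$, and $K_{\delta,\sigma}$ corresponds to a nonzero multiple of $K_{B,M_\ell}\otimes1$. So $K_{B,M_\ell}$ is a scalar by (ii). By Theorem \ref{t:hecke}, every $A_\ell\rtimes M_\ell$ is simple.
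\end{proof}

\begin{theorem}\label{t:corank}
Let $\pi_1,\dots,\pi_r$ be irreducible representations of general linear groups over $E$, all but at most one of them $\square$-irreducible. Let $\sigma$ be an irreducible representation of $G_d$. Then $\pi_1\times\dots\times\pi_r\rtimes\sigma$ is irreducible if and only if all the representations $\pi_i\rtimes\sigma$, $\pi_i\times\pi_j$ and $\pi_i\times\wt\pi_j$ $(i\ne j)$ are irreducible.
\end{theorem}

\begin{proof}
By Proposition \ref{p:dictionary}, each of these representations corresponds to a tensor product over the lines $\ell\in I$. It is irreducible exactly when all the tensor factors are simple. Apply Corollary \ref{c:hecke} to each line.
\end{proof}

We turn to unitary induction. Call a representation \emph{basic} if it is a unitary Speh representation $\tau$, or a complementary series $\tau\nu^\alpha\times\tau\nu^{-\alpha}$ with $\tau$ a unitary Speh representation and $0<\alpha<\frac12$. By Bernstein \cite{B}, products of irreducible unitary representations of general linear groups are irreducible. By Tadi\'c \cite{T}, every irreducible unitary representation of $GL_k(E)$ is a product of basic ones, and Speh representations are prime elements of the Grothendieck ring, which is a polynomial ring. So the next theorem covers induction from every irreducible unitary representation of a Levi subgroup.

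\begin{theorem}\label{t:unitary}
Let $\delta_1,\dots,\delta_r$ be basic representations, and let $\sigma$ be an irreducible unitary representation of $G_d$. Then $\delta_1\times\dots\times\delta_r\rtimes\sigma$ is irreducible if and only if $K_{\delta_i,\sigma}$ is a scalar for every $i$ such that $\delta_i$ is self-dual.
\end{theorem}

\begin{proof}
By Bernstein's theorem and Theorem \ref{t:corank}, we may assume that $r=1$.

We first show that $K_{\pi,\sigma}$ is bijective for every irreducible unitary $\pi$. Let $K(s)$ be the standard intertwining operator, multiplied by a power of $s$ so that $K(0)=K_{\pi,\sigma}$. Realize the induced representations on functions on a maximal compact subgroup. For imaginary $s$, they are unitary for inner products independent of $s$. By the geometric lemma and Frobenius reciprocity, $\pi\nu^s\rtimes\sigma$ has only scalar endomorphisms for $s$ outside a discrete set. For such imaginary $s$, the operator $K(s)$ is a multiple of an isometry. By continuity, so is the nonzero operator $K(0)$. It is thus injective, and it is bijective because its source and target have the same length.

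Now let $\pi=\delta_1$. By primality, a factor of $\pi$ on a group of positive rank is either $\pi$ or, for a complementary series, one of the $\tau\nu^{\pm\alpha}$. The latter have non-unitary central character, so they are not self-dual. The assertion follows from Theorem \ref{t:main}.
\end{proof}

\begin{example}
Condition (ii) of Theorem \ref{t:main} can be restricted neither to $\delta=\pi$ nor to factors which do not decompose further. Both examples below are for symplectic groups.

Let $\chi$ be a character of order two, and take $\pi=\chi\times\chi$ and $\sigma=1$. The operator $K_{\chi,1}$ is not a scalar, but its square is. The intertwining operator of $\chi\times\chi$ has scalar leading term, so $K_{\pi,1}$ is a scalar by multiplicativity. Nevertheless $\pi\rtimes1$ is reducible.

Let $0<\alpha<\frac12$, and take $\pi=\nu^\alpha\times\nu^{-\alpha}$ and $\sigma=\nu^{1-\alpha}\rtimes1$. Both are irreducible and unitary, so $K_{\pi,\sigma}$ is bijective. Neither $\nu^\alpha$ nor $\nu^{-\alpha}$ is self-dual. Yet $\pi\rtimes\sigma$ is reducible, because $\nu^{-\alpha}\times\nu^{1-\alpha}$ is.
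\end{example}

\begin{remark}
(i) The composite of the standard operators for $\pi\nu^s\rtimes\sigma$ and $\wt\pi\nu^{-s}\rtimes\sigma$ is a scalar function $\mu(s)^{-1}$. Condition (i) of Theorem \ref{t:main} is therefore numerical. It says that the orders of the poles of these two operators at $s=0$ add up to the order of vanishing of $\mu$ at $0$.

(ii) Theorem \ref{t:corank} fails if the full even orthogonal group is replaced by the special one. Let $\chi_1\neq\chi_2$ be characters with $\chi_i^2=1$. The principal series of the split group $SO(4)$ induced from $\chi_1\otimes\chi_2$ has an $R$-group of order two, while all its corank one inductions are irreducible.
\end{remark}

\end{document}
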